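\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cat}{{}^{\frown}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Ex}{\mathrm{Ex}}

\begin{document}
\title[Analytic subgroups and the exact completion]{Analytic Subgroups and the Exact Completion of the Category of Polish Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 54H11, 03E15; Secondary 18E08}
\keywords{Polish group, Polishable subgroup, coset relation, Borel reducibility, exact completion, group with a Polish cover}

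\begin{abstract}
We prove that an analytic subgroup of an arbitrary Polish group is Polishable unless $E_1$ embeds continuously into its coset relation. This removes both commutativity and Borelness from a theorem of Solecki. We deduce an intrinsic description of the exact completion of the category of Polish groups. Its objects are the quotients of Polish groups by analytic normal subgroups whose coset relation omits $E_1$, and its morphisms are the homomorphisms with analytic graph.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the exact completion $\Ex(\mathbf{P})$ of the regular category $\mathbf{P}$ of Polish groups. Building on the abelian case \cite{Lheart}, Lupini \cite[Theorem~4.9]{Lexact} identified $\Ex(\mathbf{P})$ with the category $\mathbf{PC}$ of groups with a Polish cover, a notion that originates in \cite{BLP}. The objects of $\mathbf{PC}$ are the quotients $G/N$ of a Polish group $G$ by a normal subgroup $N$ that is \emph{Polish} (or \emph{Polishable}), meaning that it carries a finer Polish group topology. The morphisms are the homomorphisms that have a Borel lift. This description takes the topology of $N$ as given, and it leaves open which definable quotients of Polish groups belong to the completion.

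For abelian groups and Borel subgroups, the answer involves the relation $E_1$ of eventual equality of sequences of reals. Kechris and Louveau \cite{KL} showed that $E_1$ is not Borel reducible to the coset relation of a Polish subgroup. Solecki proved the converse for analytic ideals on $\omega$ \cite{Sideals}, and later for abelian Borel subgroups and for increasing unions of sequences of Polish subgroups \cite{Scoset}. His theorem is the main tool of \cite{Lheart}. Its validity for arbitrary Polish groups is recorded as an open problem in \cite{Lexact}, where a theorem of Brown \cite{Brown} on extensions is used in its place. We solve this problem, and we do so for all analytic subgroups.

\begin{theorem}\label{thm:dichotomy}
Let $H$ be an analytic subgroup of a Polish group $G$. Exactly one of the following holds:
\begin{enumerate}
\item $H$ is a Polish subgroup of $G$;
\item $E_1$ embeds continuously into the coset relation $E_H^G$.
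\end{enumerate}
\end{theorem}

No algebraic hypothesis is placed on $G$ or $H$, and $H$ need not be normal. In particular, $E_1$ embeds into the coset relation of every analytic subgroup that is not Borel. The corresponding statement for coanalytic subgroups fails under $V=L$ (Remark~\ref{rem:coanalytic}). A question going back to \cite{KL} asks whether $E_1$ is the only obstruction to reducing a Borel equivalence relation to an orbit equivalence relation. Theorem~\ref{thm:dichotomy} gives a positive answer for all coset relations. We make no claim about other equivalence relations.

Now let $\mathbf{AC}$ be the category of \emph{groups with an analytic cover}. Its objects are the quotients $G/N$ of a Polish group by an analytic normal subgroup. Its morphisms $f:G/N\to H/M$ are the homomorphisms whose lifted graph
\[
\widehat{\Gamma}(f)=\{(g,h)\in G\times H: f(gN)=hM\}
\]
is analytic. The following strengthening of \cite[Theorem~4.9]{Lexact} assumes neither a Polish topology on $N$ nor a Borel lift of $f$.

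\begin{theorem}\label{thm:completion}
The category $\Ex(\mathbf{P})$ is equivalent to the full subcategory of $\mathbf{AC}$ spanned by the groups $G/N$ such that $E_1$ is not Borel reducible to $E_N^G$. This subcategory is equal to $\mathbf{PC}$. It contains every object of $\mathbf{AC}$ that has an injective morphism to one of its objects.
\end{theorem}

The idea of approximating $H$ by a transfinite chain of Polish subgroups is Solecki's; see \cite{Stop,FS,Scoset}. Our argument needs two further ingredients. The first deals with noncommutativity. Copies of $E_1$ are built from infinite products $\cdots x_2x_1x_0$, in which a change in one factor is conjugated by the factors to its right. One must therefore escape \emph{two-sided} translates of closed sets, whereas a Polish topology requires covers by \emph{left} translates. We close this gap with a three-step bootstrapping argument (Proposition~\ref{prop:thin}). The second ingredient is a pressing-down argument, which shows that the chain reaches $H$ even though $H$ is not known to be Borel.

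Five sections follow. Section~\ref{sec:polish} fixes notation. Section~\ref{sec:embedding} gives a criterion for embedding $E_1$, and Section~\ref{sec:covers} derives from it a Baire category theorem for subgroups that omit $E_1$. Theorem~\ref{thm:dichotomy} is proved in Section~\ref{sec:approx}, and Theorem~\ref{thm:completion} in Section~\ref{sec:completion}.

\section{Polish groups}\label{sec:polish}

In this section we collect the notions used throughout. Our references for descriptive set theory and Polish groups are \cite{Kechris,Gao}.

\subsection{Coset relations}

For a subgroup $H$ of a Polish group $G$, we write $x\mathrel{E_H^G}y$ if $x^{-1}y\in H$. Two points $a,b\in(2^\omega)^\omega$ are $E_1$-equivalent if $a_i=b_i$ for all but finitely many $i$. A \emph{reduction} of an equivalence relation $E$ to an equivalence relation $F$ is a map $f$ such that $a\mathrel{E}b\Leftrightarrow f(a)\mathrel{F}f(b)$. We say that $E$ \emph{embeds} into $F$ if there is a continuous injective reduction. The following is \cite[Theorem~4.2]{KL}.

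\begin{theorem}[Kechris--Louveau]\label{thm:KL}
The relation $E_1$ is not Borel reducible to the orbit equivalence relation of a Borel action of a Polish group on a standard Borel space.
\end{theorem}

If $H$ is a Polish subgroup, then $E_H^G$ is such an orbit equivalence relation. So the alternatives in Theorem~\ref{thm:dichotomy} exclude each other. Countable subgroups are Polish. Accordingly, \emph{until the proof of Theorem~\ref{thm:dichotomy} is complete, $H$ is an uncountable analytic subgroup of a Polish group $G$}.

\subsection{Syndetic sets and charts}

A set $F\subseteq G$ is \emph{syndetic} if $H\subseteq CF$ for some countable $C\subseteq H$. It is \emph{thin} if it is closed and not syndetic. If $F$ is thin, $A\subseteq H$ is finite, and $h\in H$, then $AFh$ is thin. The set $F\cup\{1\}$ is thin as well: either $F$ misses $H$, or $1$ belongs to a left $H$-translate of $F$.

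A \emph{chart} is a continuous map $\sigma:Y\to G$ with values in $H$, where $Y$ is a nonempty Polish space. The next lemma is standard.

\begin{lemma}\label{lem:prune}
Let $\mathcal{S}$ be a family of subsets of $G$, no countable subfamily of which covers $H$. There is a chart $\sigma:Y\to H$ such that no nonempty open subset of $Y$ is mapped into a member of $\mathcal{S}$.
\end{lemma}

\begin{proof}
Let $\pi:\omega^\omega\to H$ be a continuous surjection. Let $O$ be the largest open set whose image is covered by countably many members of $\mathcal{S}$. Then $Y=\omega^\omega\setminus O$ is nonempty, and we take $\sigma=\pi|_Y$. If $V$ is open and $\pi(V\cap Y)$ lies in a member of $\mathcal{S}$, then $V\subseteq O$.
\end{proof}

\subsection{Strings}

By a \emph{Cantor set} we mean a subset \emph{of $H$} homeomorphic to $2^\omega$. Such sets exist, since $H$ is uncountable and analytic. For a Cantor set $L$, put
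\[
\Delta(L)=\{\ell^{-1}\ell':\ell,\ell'\in L,\ \ell\neq\ell'\}.
\]
A \emph{string} is a finite sequence $\bC=(C_0,\dots,C_n)$ of Cantor sets. We write
\[
\Pi\bC=C_n\cdots C_1C_0,\qquad \bC\cat L=(C_0,\dots,C_n,L).
\]
A \emph{refinement} of $\bC$ is a string $(C_0',\dots,C_n')$ with $C_i'\subseteq C_i$ for all $i$.

\section{Embedding $E_1$}\label{sec:embedding}

In this section we isolate a class of closed sets such that any countable cover of $H$ by them produces a copy of $E_1$.

\subsection{A fusion lemma}

The following is a variant of the fusion constructions of \cite{KL}. Let $Z=\prod_{i\in\omega}Z_i$, where each $Z_i$ is homeomorphic to $2^\omega$, and put
\[
R_n=\{(x,y)\in Z\times Z: x_i=y_i\text{ for all }i>n\}.
\]

\begin{lemma}\label{lem:E1}
For $n\in\omega$, let $S_n\subseteq Z\times Z$ be a closed set such that $S_n\cap R_n$ is nowhere dense in $R_n$. There is a continuous $f:(2^\omega)^\omega\to Z$ such that, for all $a,b,n$:
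\begin{enumerate}
\item if $a_i=b_i$ for all $i>n$, then $(f(a),f(b))\in R_n$;
\item if $a_i\neq b_i$ for some $i\geq n$, then $(f(a),f(b))\notin S_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enumerate $\omega\times\omega$ so as to identify $(2^\omega)^\omega$ with $2^\omega$. Let $m_j$ be the index $i$ such that the $j$-th digit of $a$ is a digit of $a_i$. For $s,t\in 2^j$, write $s\sim_i t$ if $s(l)=t(l)$ for all $l<j$ with $m_l\geq i$. A \emph{box} is a product $U=\prod_iU_i$ of nonempty clopen sets $U_i\subseteq Z_i$, almost all equal to $Z_i$. We construct boxes $U^s$, decreasing along branches, such that for $s,t\in 2^j$:
\begin{enumerate}
\item[(a)] $U^s_i$ has diameter at most $2^{-j}$ for $i<j$;
\item[(b)] $U^s_i=U^t_i$ if $s\sim_i t$;
\item[(c)] $(U^s\times U^t)\cap S_n=\varnothing$ if $s\not\sim_n t$.
\end{enumerate}
Letting $f(a)$ be the point of $\bigcap_jU^{a|j}$ then proves the lemma.

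Put $U^\varnothing=Z$. Suppose that level $j$ has been constructed, and let $m=m_j$. Start with $U^{s0}=U^{s1}=U^s$. We shrink these boxes in rounds $n=0,\dots,m$. During round $n$ we maintain the condition
\begin{equation}\tag{$*_n$}
U^{s\varepsilon}_i=U^{t\eta}_i\quad\text{whenever $s\sim_i t$ and either $i>n$ or $\varepsilon=\eta$.}
\end{equation}
Note that $(*_0)$ holds initially, and that $(*_n)$ implies $(*_{n+1})$.

In round $n$, consider in turn each pair $w=s\varepsilon$, $w'=t\eta$ with $s\sim_n t$ and $\varepsilon\neq\eta$. By $(*_n)$, the set $U^w\times U^{w'}$ meets $R_n$, so it meets $R_n\setminus S_n$. Hence there are boxes $V\subseteq U^w$ and $V'\subseteq U^{w'}$ with $V_i=V_i'$ for $i>n$ and $(V\times V')\cap S_n=\varnothing$. Replace by $V_i$ the factor $U^w_i$ and all factors that $(*_n)$ requires to equal it. Do the same with $V_i'$ and $U^{w'}_i$. There is no conflict, because for $i\leq n$ the condition $(*_n)$ does not link $U^w_i$ to $U^{w'}_i$.

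After round $m$, the condition $(*_m)$ is exactly (b) for level $j+1$. If $s\varepsilon\not\sim_n t\eta$, then either $s\not\sim_n t$ or this pair was treated in round $n$, so (c) holds. A last shrinking that respects (b) gives (a).
\end{proof}

\subsection{Avoidable sets}

\begin{definition}\label{def:avoidable}
Let $F\subseteq G$ be closed. A pair $(\bC,\bD)$ of strings \emph{avoids} $F$ if
\[
(\Pi\bC')^{-1}(\Pi\bD')\not\subseteq F
\]
for all refinements $\bC'$ of $\bC$ and $\bD'$ of $\bD$. The set $F$ is \emph{avoidable} if, for any strings $\bC,\bD$ of equal length, there are refinements $\bC',\bD'$ and a Cantor set $L$ such that:
\begin{enumerate}
\item $C_i'=D_i'$ whenever $C_i=D_i$;
\item $(\bC'\cat L,\bD'\cat L)$ avoids $F$.
\end{enumerate}
\end{definition}

Condition (2) persists when $L$ is replaced by a left $H$-translate of a Cantor subset of $L$. Any two Cantor subsets of $L$ contain distinct points, so (2) holds whenever
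\begin{equation}\label{eq:sufficient}
(\Pi\bC')^{-1}\Delta(L)(\Pi\bD')\cap F=\varnothing.
\end{equation}

\begin{proposition}\label{prop:tower}
If $H$ is covered by avoidable sets $F_k$, $k\in\omega$, then $E_1$ embeds into $E_H^G$.
\end{proposition}

\begin{proof}
Fix a complete compatible metric $d$ on $G$. We construct a sequence of \emph{columns}. At any moment finitely many columns exist. Each is a finite family of pairwise disjoint Cantor sets, called its \emph{cells}, and the union of its cells can only decrease with time. Initially there is only column $0$, with a single cell.

At the start of stage $k$, replace every cell by two disjoint Cantor subsets of diameter at most $2^{-k}$. Let $0,\dots,n$ be the existing columns. A \emph{selection} is a choice of one cell from each of them. We treat the ordered pairs $(s,t)$ of selections one at a time, and create one new column for each pair.

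Suppose that columns $0,\dots,m-1$ exist when we reach $(s,t)$. Let $\bC$ be the string consisting of the current versions of the cells chosen by $s$, followed by the single cells of columns $n+1,\dots,m-1$. Define $\bD$ in the same way from $t$. Take $\bC',\bD',L$ as in Definition~\ref{def:avoidable} for $F_k$. Shrink the cells involved to the entries of $\bC'$ and $\bD'$, and create column $m$ with the single cell $L$. By compactness we can take $L$ so close to $1$ that
\[
d(\ell y,y)\leq 2^{-m}
\]
for every $\ell\in L$ and every product $y=x_{m-1}\cdots x_0$ with $x_i$ in a cell of column $i$.

Let $Z_i$ be the intersection, over all moments, of the union of the cells of column $i$. The splitting at the start of each stage ensures that $Z_i$ is a Cantor set. On $Z=\prod_iZ_i$, the maps $\psi_m(x)=x_m\cdots x_0$ converge uniformly to a continuous map $\varphi:Z\to G$. For $(x,y)\in R_m$ the factors beyond the $m$-th cancel, so
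\begin{equation}\label{eq:cancel}
\varphi(x)^{-1}\varphi(y)=\psi_m(x)^{-1}\psi_m(y)\in H.
\end{equation}

Put $S_0=\{(x,y):\varphi(x)=\varphi(y)\}$. If column $m\geq1$ was created at stage $k$ together with $\bC',\bD'$, put
\[
S_m=\{(x,y): x_i\in C_i'\text{ and }y_i\in D_i'\text{ for }i<m,\ \varphi(x)^{-1}\varphi(y)\in F_k\}.
\]
These sets are closed. By \eqref{eq:cancel}, $S_0\cap R_0$ is the diagonal, which is nowhere dense in $R_0$. For $m\geq 1$, a nonempty open subset of $R_m$ contained in $S_m$ would give, by \eqref{eq:cancel}, refinements showing that $(\bC'\cat L,\bD'\cat L)$ does not avoid $F_k$. Thus Lemma~\ref{lem:E1} applies and yields a map $f$.

At each stage, every $(x,y)\in Z\times Z$ lies in the cells of some pair of selections. Hence a pair outside $\bigcup_mS_m$ satisfies $\varphi(x)^{-1}\varphi(y)\notin\bigcup_kF_k$, and so $\varphi(x)^{-1}\varphi(y)\notin H$. Together with \eqref{eq:cancel}, this shows that $\varphi\circ f$ reduces $E_1$ to $E_H^G$. It is injective because $(f(a),f(b))\notin S_0$ for $a\neq b$.
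\end{proof}

\section{Closed covers}\label{sec:covers}

In this section we prove the following substitute for the Baire Category Theorem.

\begin{theorem}\label{thm:baire}
Suppose that $E_1$ does not embed into $E_H^G$. There is a chart $\rho:X\to H$ such that $\overline{\rho(U)}$ is syndetic for every nonempty open $U\subseteq X$. In particular, $H$ is not covered by countably many thin sets.
\end{theorem}

\subsection{Absorbing sets}

\begin{definition}
A set $N\subseteq G$ is \emph{absorbing} if there are a string $\bC$ and $z\in H$ such that
\[
(\Pi\bC')^{-1}\Delta(L)z\cap N\neq\varnothing
\]
for every refinement $\bC'$ of $\bC$ and every Cantor set $L$.
\end{definition}

The point of this notion is that the factor on the right is a single element. Supersets of absorbing sets are absorbing.

\begin{lemma}\label{lem:absorb}
If a closed set $F$ is not avoidable, then $F^{-1}F$ is absorbing.
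\end{lemma}

\begin{proof}
Suppose that $F^{-1}F$ is not absorbing, and let $\bC,\bD$ be strings of equal length. Whenever we shrink $C_i$ or $D_i$ below, we shrink the other in the same way if the two were equal.

Suppose first that there are no refinement $\bC'$ of $\bC$ and no $z\in H$ with $(\Pi\bC')^{-1}z\subseteq F$. Then $(\bC\cat L,\bD\cat L)$ avoids $F$ for any $L$. Indeed, given refinements, fix $\ell,\ell'$ in their last entries and a product $y'$ of points from the other entries of the second, and consider $z=\ell^{-1}\ell'y'$.

Otherwise we may refine so that $(\Pi\bC)^{-1}z\subseteq F$ for some $z\in H$. Refining again, we find $L$ such that $(\Pi\bD)^{-1}\Delta(L)z$ misses $F^{-1}F$. Let $y\in\Pi\bC$, $y'\in\Pi\bD$, and $g\in\Delta(L)$. If $y^{-1}gy'\in F$, then
\[
(y')^{-1}g^{-1}z=(y^{-1}gy')^{-1}(y^{-1}z)\in F^{-1}F,
\]
which is impossible because $g^{-1}\in\Delta(L)$. So \eqref{eq:sufficient} holds. In both cases we have verified Definition~\ref{def:avoidable}.
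\end{proof}

\subsection{Shrinking Cantor sets}

For $N\subseteq G$, put $N^*=N\cup N^{-1}\cup\{1\}$. A chart $\sigma:Y\to H$ \emph{escapes} $N$ if $\sigma(V)^{-1}\sigma(V)\not\subseteq N$ for every nonempty open $V\subseteq Y$.

\begin{lemma}\label{lem:shrink}
Let $C_1,\dots,C_q$ be Cantor sets, let $u,v:\prod_iC_i\to H$ be continuous, and let $N\subseteq G$ be closed. Suppose that a single chart $\sigma:Y\to H$ escapes $(ANB^{-1})^*$ for all finite subsets $A$ of the range of $u$ and $B$ of the range of $v$. Then there are Cantor sets $C_i'\subseteq C_i$ and $L$ such that
\[
u(p)^{-1}\Delta(L)v(p')\cap N=\varnothing\qquad\text{for all }p,p'\in\textstyle\prod_iC_i'.
\]
\end{lemma}

\begin{proof}
For $t\in2^{<\omega}$ we construct nonempty open sets $V_t\subseteq Y$ and nonempty relatively clopen sets $C_{i,t}\subseteq C_i$, starting from $Y$ and $C_i$. Suppose that this has been done for all $t\in 2^n$. Choose two distinct points in each $C_{i,t}$, and let $P_i$ be the finite set of points chosen in $C_i$. Put $A=u(\prod_iP_i)$ and $B=v(\prod_iP_i)$. For each $t\in2^n$, choose $x,x'\in V_t$ such that $g=\sigma(x)^{-1}\sigma(x')\notin(ANB^{-1})^*$. Then
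\begin{equation}\label{eq:open}
g\neq1\qquad\text{and}\qquad u(p)^{-1}g^{\pm1}v(p')\notin N
\end{equation}
for all $p,p'\in\prod_iP_i$.

These are finitely many open conditions. We can therefore choose neighborhoods $V_{t0},V_{t1}$ of $x,x'$ with closures in $V_t$, and disjoint clopen neighborhoods $C_{i,t0},C_{i,t1}\subseteq C_{i,t}$ of the two chosen points, so that \eqref{eq:open} holds for all $g\in\sigma(V_{t0})^{-1}\sigma(V_{t1})$ and all $p,p'\in\prod_i\bigcup_{s\in2^{n+1}}C_{i,s}$. We take all these sets of diameter at most $2^{-n}$, using a complete metric on $Y$.

Put $C_i'=\bigcap_n\bigcup_{t\in2^n}C_{i,t}$. The map sending $b\in2^\omega$ to the image under $\sigma$ of the point of $\bigcap_nV_{b|n}$ is continuous and injective. Its range $L$ is as required.
\end{proof}

\subsection{Thin sets are avoidable}

\begin{proposition}\label{prop:thin}
Suppose that $\rho:X\to H$ is a chart such that $\overline{\rho(U)}$ is not avoidable for any nonempty open $U\subseteq X$. Then every thin set is avoidable.
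\end{proposition}

\begin{proof}
Call a closed set $N$ \emph{small} if $\rho$ escapes $gNh$ for all $g,h\in H$. Since $\rho(U)^{-1}\rho(U)$ is symmetric, the inverse of a small set is small. By Lemma~\ref{lem:absorb}, every closed set containing some $\rho(U)^{-1}\rho(U)$ is absorbing. Therefore:
\begin{equation}\label{eq:small}
\text{if $N$ is closed and no $gNh$ with $g,h\in H$ is absorbing, $N$ is small.}
\end{equation}
Define charts $\rho_r:X^r\to H$ by $\rho_r(x_1,\dots,x_r)=\rho(x_r)\cdots\rho(x_1)$.

\smallskip
\noindent\emph{Claim. If $N_1,\dots,N_r$ are small, then $\rho_r$ escapes $N_1\cup\dots\cup N_r$.}

Let $U_1,\dots,U_r\subseteq X$ be nonempty and open. We choose $x_j,x_j'\in U_j$ recursively so that $g_j=\rho(x_j)\cdots\rho(x_1)$ and $g_j'=\rho(x_j')\cdots\rho(x_1')$ satisfy
\[
g_j^{-1}g_j'\notin N_1\cup\dots\cup N_j.
\]
Put $g=g_{j-1}$ and $g'=g'_{j-1}$, both equal to $1$ if $j=1$. By continuity there is a nonempty open $U\subseteq U_j$ such that $g^{-1}\rho(U)^{-1}\rho(U)g'$ misses the closed set $N_1\cup\dots\cup N_{j-1}$. As $N_j$ is small, there are $x_j,x_j'\in U$ with $\rho(x_j)^{-1}\rho(x_j')\notin gN_j(g')^{-1}$. This proves the claim.

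\smallskip
We now apply Lemma~\ref{lem:shrink} three times. In the first two steps we are given a string $\bC$ and $z\in H$. There we take $u$ to be the product map onto $\Pi\bC$, and $v$ to be constantly $z$.

\smallskip
\noindent\emph{Step 1. Thin sets are small.}

By \eqref{eq:small}, it suffices to show that a thin set $N$ is not absorbing. Fix $\bC$ and $z$. The set $M=Nz^{-1}\cup\{1\}$ is thin. By Lemma~\ref{lem:prune}, there is a chart $\sigma:Y\to H$ such that $\sigma^{-1}(hM)$ is nowhere dense for all $h\in H$. For $a\in H$, the closed set
\[
\{(x,x')\in Y\times Y:\sigma(x)^{-1}\sigma(x')\in aM\}
\]
has nowhere dense vertical sections. So it is nowhere dense, as is its reflection in the diagonal. Hence $\sigma$ escapes $(ANz^{-1})^*$ for every finite $A\subseteq H$. Lemma~\ref{lem:shrink} gives a refinement $\bC'$ and $L$ with $(\Pi\bC')^{-1}\Delta(L)z\cap N=\varnothing$.

\smallskip
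\noindent\emph{Step 2. If $F$ is thin and $A_0,B_0\subseteq H$ are finite, then $A_0FB_0$ is small.}

Two-sided translates of $N=A_0FB_0$ have the same form, so again it suffices to show that $N$ is not absorbing. Fix $\bC$ and $z$. For every finite $A\subseteq H$,
\[
ANz^{-1}=\bigcup_{b\in B_0}AA_0Fbz^{-1}
\]
is a union of $|B_0|$ thin sets. The set $\{1\}$ is also thin. By Step~1, $(ANz^{-1})^*$ is a union of $r=2|B_0|+1$ small sets. The number $r$ \emph{does not depend on $A$}. By the Claim, the single chart $\rho_r$ escapes all these sets, and Lemma~\ref{lem:shrink} applies as before.

\smallskip
\noindent\emph{Step 3. Every thin set $F$ is avoidable.}

Let $\bC,\bD$ be strings of equal length. Consider the finite list consisting of the sets $C_i$ and of those $D_i$ that differ from $C_i$. On its Cartesian product, let $u$ and $v$ be the product maps onto $\Pi\bC$ and $\Pi\bD$. Here $v$ uses the coordinate $C_i$ when $D_i=C_i$. By Step~2, for all finite $A,B\subseteq H$ the set $(AFB^{-1})^*$ is a union of three small sets, so $\rho_3$ escapes it. Lemma~\ref{lem:shrink} gives $\bC',\bD',L$ that satisfy \eqref{eq:sufficient} and Definition~\ref{def:avoidable}(1).
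\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:baire}]
By Proposition~\ref{prop:tower} and Lemma~\ref{lem:prune}, there is a chart $\rho:X\to H$ such that no $\overline{\rho(U)}$ is avoidable. By Proposition~\ref{prop:thin}, no $\overline{\rho(U)}$ is thin. The last assertion follows from the Baire Category Theorem in $X$.
\end{proof}

\section{Polish approximations}\label{sec:approx}

In this section we assume that $E_1$ does not embed into $E_H^G$, and we prove that $H$ is Polish. Let $K$ be any Polish subgroup of $G$ containing $H$. Then $H$ is analytic in $K$, and $E_1$ does not embed into $E_H^K$. So Theorem~\ref{thm:baire} holds with $K$ in place of $G$.

\subsection{Refining the topology}

\begin{lemma}\label{lem:hull}
Let $K$ be a Polish subgroup of $G$ containing $H$. There is a Polish subgroup $K^+$ of $K$, containing $H$ as a dense subgroup, such that:
\begin{enumerate}
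\item if $F$ is closed in $K$ and syndetic, then $F\cap K^+$ has nonempty interior in $K^+$;
\item every identity neighborhood of $K^+$ contains $H\cap\overline{F^{-1}F}$ for some syndetic set $F$ closed in $K$, the closure being taken in $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Closed sets, closures, and charts refer to $K$. Let $\rho:X\to H$ be given by Theorem~\ref{thm:baire}. For nonempty open $U\subseteq X$, put $F_U=\overline{\rho(U)}$ and $Q_U=\overline{\rho(U)^{-1}\rho(U)}$. Call a closed set \emph{large} if it contains $F^{-1}F$ for some closed syndetic $F$. Each $Q_U$ is large and symmetric. Large sets are syndetic, and their conjugates by elements of $H$ are large. Every closed identity neighborhood of $K$ is large, by separability.

The Baire Category Theorem gives the following:
\begin{quote}
$(\dagger)$ if $F$ is closed and syndetic, then every chart maps some nonempty open set into $hF$ for some $h\in H$.
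\end{quote}
Applying $(\dagger)$ twice to restrictions of $\rho$, we see that the intersection of two large sets contains some $Q_U$, with $U$ in a fixed countable basis of $X$.

Next, \emph{every closed syndetic $F$ contains $gQ$ for some $g\in H$ and some large $Q$}. Indeed, $(\dagger)$ applied to $(x_1,x_2)\mapsto\rho(x_1)\rho(x_2)$ gives $U_1,U_2$ and $h\in H$ with
\begin{equation}\label{eq:product}
F_{U_1}F_{U_2}\subseteq hF.
\end{equation}
Applied to $x\mapsto\rho(x)^{-1}$ on $U_2$, it gives $U\subseteq U_2$ and $h'\in H$ with $\rho(U)^{-1}\subseteq h'F_{U_1}$. Thus $\rho(U)^{-1}\rho(U)\subseteq h'hF$, and so $Q_U\subseteq h'hF$.

Now let $Q\supseteq F^{-1}F$ be large, and take $U_1,U_2,h$ as in \eqref{eq:product}. By the preceding paragraph, $F_{U_i}\supseteq g_iQ_i$ with $g_i\in H$ and $Q_i$ large. The set $g_1Q_1g_2Q_2$ contains $g_1g_2$ and is contained in $hF$. Hence
\[
(g_2^{-1}Q_1g_2)Q_2\subseteq F^{-1}F\subseteq Q.
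\]

It follows that the traces on $H$ of the large sets form a basis of identity neighborhoods for a group topology $\tau$. This topology refines that of $K$ and is first countable, so it is metrizable. It is separable because large sets are syndetic. Let $K^+$ be the two-sided completion of $(H,\tau)$, which is a Polish group \cite[Sections~2.1 and~2.2]{Gao}.

The inclusion of $H$ extends to a continuous homomorphism $K^+\to K$, and we check that it is injective. Let $(h_n)$ be a $\tau$-Cauchy sequence converging to $1$ in $K$, and let $Q$ be large. Then $h_m^{-1}h_n\in Q$ for all large $m,n$. Letting $m\to\infty$ gives $h_n\in Q$, as $Q$ is closed in $K$. So $h_n\to1$ in $\tau$.

We may thus regard $K^+$ as a Polish subgroup of $K$, and (2) holds by construction. A large set $Q$ contains the closure of $Q\cap H$ in $K^+$, which is an identity neighborhood of $K^+$. This proves (1).
\end{proof}

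\subsection{Negligible sets}

Define Polish subgroups $K_\alpha$ for $\alpha<\omega_1$ as follows. Let $K_0$ be the closure of $H$ in $G$, and let $K_{\alpha+1}=K_\alpha^+$. For limit $\lambda$, identify $\bigcap_{\alpha<\lambda}K_\alpha$ with the diagonal of $\prod_{\alpha<\lambda}K_\alpha$, which is a closed subgroup, and let $K_\lambda$ be the closure of $H$ in it. Then $H$ is dense in each $K_\alpha$, and the inclusions $K_\beta\to K_\alpha$ for $\alpha\leq\beta$ are continuous.

We say \emph{$\alpha$-open} and \emph{$\alpha$-closed} for open and closed subsets of $K_\alpha$. We write $\cl_\alpha B$ and $\Int_\alpha B$ for the closure and the interior of $B\cap K_\alpha$ in $K_\alpha$. For each $\alpha$, fix a complete compatible metric on $K_\alpha$ and a countable basis $\mathcal{O}_\alpha$. If $\lambda$ is a limit, the sets $O\cap K_\lambda$ with $O\in\bigcup_{\alpha<\lambda}\mathcal{O}_\alpha$ form a countable basis of $K_\lambda$.

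A subset of $H$ is \emph{negligible} if it is covered by countably many non-syndetic sets, each of which is $\alpha$-closed for some $\alpha$. The negligible sets form a $\sigma$-ideal that is invariant under left translation by $H$. Theorem~\ref{thm:baire}, applied in $K_\beta$ for large $\beta$, shows that $H$ is not negligible. If $O$ is nonempty and $\alpha$-open, then $O\cap H$ is syndetic, and hence not negligible.

\begin{lemma}\label{lem:boundary}
If $F$ is $\alpha$-closed, then $(F\cap H)\setminus\Int_{\alpha+1}F$ is negligible.
\end{lemma}

\begin{proof}
The set $N=(F\cap K_{\alpha+1})\setminus\Int_{\alpha+1}F$ is $(\alpha+1)$-closed. Suppose that it is syndetic. By Lemma~\ref{lem:hull}(1), there are $h\in H$ and an identity neighborhood $V$ of $K_{\alpha+2}$ with $hV^{-1}V\subseteq N$. The set $M=\cl_\alpha(V\cap H)$ is syndetic, so $\Int_{\alpha+1}M\neq\varnothing$. Therefore $M^{-1}M$ contains an identity neighborhood of $K_{\alpha+1}$. As $F$ is $\alpha$-closed, $hM^{-1}M\subseteq F$. Thus $h\in\Int_{\alpha+1}F$, contradicting $h\in N$.
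\end{proof}

For $B\subseteq H$, let $B^\alpha$ be the set of $x\in K_\alpha$ such that $B\cap O$ is non-negligible for every $\alpha$-open $O\ni x$. This is an $\alpha$-closed subset of $\cl_\alpha B$, and $B\setminus B^\alpha$ is negligible by second countability. In particular, $B^\alpha$ is syndetic if $B$ is not negligible. Put
\[
Q_\alpha(B)=\cl_\alpha\bigl((B^\alpha)^{-1}B^\alpha\bigr).
\]
Let $\alpha\leq\beta$. An $\alpha$-open set that meets $B^\alpha$ meets $B$ in a non-negligible set, so it meets $B^\beta$. It follows that
\begin{equation}\label{eq:coherent}
B^\beta\subseteq B^\alpha\subseteq\cl_\alpha B^\beta,\qquad
Q_\beta(B)\subseteq Q_\alpha(B)\subseteq\cl_\alpha Q_\beta(B).
\end{equation}

Fix a continuous surjection $\pi:\omega^\omega\to H$, for the topology of $G$. For $s\in\omega^{<\omega}$, put $H_s=\{\pi(t):t\supseteq s\}$.

\begin{lemma}\label{lem:regress}
Let $\lambda$ be a limit ordinal. Every identity neighborhood of $K_{\lambda+1}$ contains $H\cap Q_\lambda(B)$ for some non-negligible set of the form $B=H_t\cap O$, where $t\in\omega^{<\omega}$, $O\in\mathcal{O}_\alpha$, and $\alpha<\lambda$.
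\end{lemma}

\begin{proof}
Let $F$ be $\lambda$-closed, and suppose that $H\subseteq\bigcup_kh_kF$ with $h_k\in H$. By Lemma~\ref{lem:hull}(2), it suffices to find a non-negligible $B$ of the stated form with $B^\lambda\subseteq h_kF$ for some $k$. Suppose that there is none. We construct non-negligible sets $B_k=H_{t_k}\cap O_k$ of the stated form, starting with $t_0=\varnothing$ and any nonempty $O_0$.

Since $B_k^\lambda\not\subseteq h_kF$, the set $B_k\setminus h_kF$ is not negligible. The $\lambda$-open set $(O_k\cap K_\lambda)\setminus h_kF$ is a countable union of basic sets $O\cap K_\lambda$ that have diameter at most $2^{-k}$ and whose $\lambda$-closures it contains. Choose one such $O=O_{k+1}$, and a proper extension $t_{k+1}$ of $t_k$, so that $H_{t_{k+1}}\cap O_{k+1}$ is not negligible.

Pick $x_k\in B_k$. This sequence converges in $K_\lambda$ to a point outside $\bigcup_kh_kF$. It also converges in $G$ to $\pi(\bigcup_kt_k)\in H$, a contradiction.
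\end{proof}

\begin{lemma}\label{lem:gap}
If $H\neq K_{\lambda+1}$, there are $s\in\omega^{<\omega}$ and a nonempty $(\lambda+1)$-open set $W\subseteq (H_s)^\lambda$ such that $W\cap H_s$ is negligible.
\end{lemma}

\begin{proof}
Suppose that there are no such $s$ and $W$. Put $O_s=\Int_{\lambda+1}(H_s)^\lambda$. Then $O_\varnothing=K_{\lambda+1}$, and $H_s\setminus O_s$ is negligible by Lemma~\ref{lem:boundary}. If $W\subseteq O_s$ is nonempty and $(\lambda+1)$-open, then $W\cap H_{s\cat n}$ is non-negligible for some $n$, so $W$ meets $O_{s\cat n}$. Thus each set $O_s\setminus\bigcup_nO_{s\cat n}$ is nowhere dense in $K_{\lambda+1}$.

Let $x\in K_{\lambda+1}$ lie outside all these sets. Then there is $t\in\omega^\omega$ with $x\in O_{t|k}$ for all $k$. So $x$ is in the closure in $G$ of every $H_{t|k}$, which gives $x=\pi(t)\in H$. Hence $H$ is a comeager subgroup of $K_{\lambda+1}$, and $H=K_{\lambda+1}$.
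\end{proof}

\subsection{Pressing down}

We use Fodor's lemma \cite[Theorem~8.7]{Jech}: a regressive function on a stationary subset of $\omega_1$ is constant on a stationary set. We also use that a countable union of nonstationary sets is nonstationary.

\begin{lemma}\label{lem:stationary}
Let $B\subseteq H$ be non-negligible, let $\Lambda\subseteq\omega_1$ be a stationary set of limit ordinals, and let $g_\lambda\in H$ for $\lambda\in\Lambda$. Then $g_\lambda^{-1}g_\mu\in Q_\lambda(B)$ for some $\lambda<\mu$ in $\Lambda$.
\end{lemma}

\begin{proof}
Suppose not, and write $Q_\alpha$ for $Q_\alpha(B)$. We first show how to split a stationary set $T\subseteq\Lambda$. Call $\lambda\in T$ \emph{isolated} if there are $\alpha<\lambda$ and $O\in\mathcal{O}_\alpha$ such that $g_\lambda\in O$ and $\{\nu\in T:g_\nu\in O\}$ is nonstationary. The isolated points form a nonstationary set, since otherwise Fodor's lemma would give a single $O$ that works for stationarily many of them.

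Choose $\lambda<\mu$ in $T$, neither of them isolated. The point $g_\lambda^{-1}g_\mu$ is outside the $\lambda$-closed set $Q_\lambda$, so it is outside $\cl_\alpha Q_\lambda$ for some $\alpha<\lambda$. By \eqref{eq:coherent}, it is outside $Q_\alpha$. Choose neighborhoods $O_0,O_1\in\mathcal{O}_\alpha$ of $g_\lambda,g_\mu$ whose $\alpha$-closures $P_0,P_1$ satisfy $P_0^{-1}P_1\cap Q_\alpha=\varnothing$. Both sets $\{\nu\in T:g_\nu\in P_i\}$ are stationary.

Fix $t_\lambda\in\omega^\omega$ with $\pi(t_\lambda)=g_\lambda$. By iterating this splitting, we obtain for $u\in2^{<\omega}$ stationary sets $\Lambda_u$ decreasing along branches, ordinals $\alpha_u$, and $\alpha_u$-closed sets $P_{u0},P_{u1}$ such that:
\begin{enumerate}
\item[(a)] $P_{u0}^{-1}P_{u1}\cap Q_{\alpha_u}=\varnothing$, and $g_\lambda\in P_{ui}$ for $\lambda\in\Lambda_{ui}$;
\item[(b)] if $u\in2^n$, then $t_\lambda|n$ is the same for all $\lambda\in\Lambda_u$;
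\item[(c)] if $u\in2^n$, then $\{g_\lambda:\lambda\in\Lambda_u\}$ has diameter at most $2^{-n}$ in $K_{\alpha_w}$ for each proper initial segment $w$ of $u$.
\end{enumerate}
Conditions (b) and (c) are arranged by passing to a stationary piece of a countable partition.

For $b\in2^\omega$, choose $\lambda_n\in\Lambda_{b|n}$. By (b), the sequence $(g_{\lambda_n})$ converges in $G$ to some $x_b\in H$. By (c), it also converges in each $K_{\alpha_{b|k}}$, necessarily to the same point. Hence $x_b\in P_{b|(k+1)}$ for all $k$.

Let $\gamma=\sup_u\alpha_u<\omega_1$. If $b$ precedes $b'$ lexicographically, then (a) and \eqref{eq:coherent} give $x_b^{-1}x_{b'}\notin Q_\gamma$. So each left translate of $B^\gamma$ contains $x_b$ for at most one $b$. This is impossible, because $B^\gamma$ is syndetic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
It remains to show that $H=K_\alpha$ for some $\alpha<\omega_1$. Suppose not. For each limit $\lambda$, take $s_\lambda$ and $W_\lambda$ as in Lemma~\ref{lem:gap}, and pick $g_\lambda\in W_\lambda\cap H$. Lemma~\ref{lem:regress} gives a non-negligible set $B_\lambda$ with
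\[
g_\lambda\bigl(H\cap Q_\lambda(B_\lambda)\bigr)\subseteq W_\lambda.
\]
The set $B_\lambda$ is determined by an ordinal below $\lambda$ together with one of countably many further choices. By Fodor's lemma, there is a stationary set $\Lambda$ on which $s_\lambda=s$ and $B_\lambda=B$ are constant.

Let $\lambda<\mu$ in $\Lambda$. Then
\[
g_\mu\in W_\mu\subseteq(H_s)^\mu\subseteq(H_s)^{\lambda+1}.
\]
On the other hand, $W_\lambda$ is $(\lambda+1)$-open and $W_\lambda\cap H_s$ is negligible, so $W_\lambda$ misses $(H_s)^{\lambda+1}$. Thus $g_\mu\notin W_\lambda$, and $g_\lambda^{-1}g_\mu\notin Q_\lambda(B)$. This contradicts Lemma~\ref{lem:stationary}.
\end{proof}

\begin{remark}\label{rem:coanalytic}
Theorem~\ref{thm:dichotomy} cannot be extended to coanalytic subgroups in ZFC, even for $G=(\mathbb{Z}/2)^\omega$. By Mycielski's theorem \cite[Theorem~19.1]{Kechris}, $G$ has a linearly independent subset $P$ homeomorphic to $2^\omega$. If $V=L$, then $P$ has an uncountable coanalytic subset $T$ with no perfect subset \cite[Chapter~25]{Jech}. Each $x$ in the $\sigma$-compact span of $P$ has a finite support in $P$, and the relation ``$p$ is in the support of $x$'' is Borel. So the span $H$ of $T$ is coanalytic. Every analytic subset of $H$ is countable, because the union of the supports of its elements is an analytic subset of $T$. Hence $H$ is not Borel, and no continuous injection maps an $E_1$-class into a coset of $H$.
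\end{remark}

\section{The exact completion}\label{sec:completion}

In this section we apply Theorem~\ref{thm:dichotomy} to the objects and the morphisms of $\Ex(\mathbf{P})$.

\subsection{Recognizing Polish subgroups}

Theorems~\ref{thm:dichotomy} and~\ref{thm:KL} give the following at once.

\begin{corollary}\label{cor:objects}
For an analytic subgroup $H$ of a Polish group $G$, the following assertions are equivalent:
\begin{enumerate}
\item $H$ is a Polish subgroup;
\item $E_H^G$ is Borel reducible to the orbit equivalence relation of a Borel action of a Polish group;
\item $E_1$ is not Borel reducible to $E_H^G$.
\end{enumerate}
\end{corollary}

\begin{corollary}
Suppose that a Borel action of a Polish group $G$ on a standard Borel space $X$ preserves an analytic equivalence relation $E$, and that $E_1$ is not Borel reducible to $E$. Then the stabilizer of each $E$-class is a Polish subgroup of $G$.
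\end{corollary}

\begin{proof}
The stabilizer $\{g\in G:gx\mathrel{E}x\}$ is analytic, and $g\mapsto gx$ reduces its coset relation to $E$.
\end{proof}

\subsection{Homomorphisms}

A \emph{lift} of a homomorphism $f:G/N\to H/M$ is a function $\phi:G\to H$ with $\phi(g)M=f(gN)$ for all $g$. The next result extends \cite[Proposition~4.6]{Lexact}, which gives the equivalence of (3) and (4) when $N$ is Polish. The factorization in the proof of (2)$\Rightarrow$(3) is the one used in \cite[Proposition~4.8]{Lexact}. The use of the dichotomy follows the abelian case \cite{Lheart}, and Brown's theorem is not needed.

\begin{proposition}\label{prop:morphisms}
Let $G/N$ be a group with an analytic cover, let $H/M$ be a group with a Polish cover, and let $f:G/N\to H/M$ be a homomorphism. The following assertions are equivalent:
\begin{enumerate}
\item $\widehat{\Gamma}(f)$ is analytic;
\item $f$ has a Baire measurable lift;
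\item $f$ has a Borel lift;
\item $\widehat{\Gamma}(f)$ is a Polish subgroup of $G\times H$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1)$\Rightarrow$(2) This follows from the Jankov--von Neumann uniformization theorem \cite[Theorem~18.1]{Kechris}.

(2)$\Rightarrow$(3) A Baire measurable lift $\phi$ is continuous on a dense $G_\delta$ set $C\subseteq G$ \cite[Theorem~8.38]{Kechris}. The Borel set $\{(x,y):y\in C,\ y^{-1}x\in C\}$ has comeager vertical sections, so it has a Borel uniformization $a:G\to G$ \cite[Theorem~18.6]{Kechris}. Then $x\mapsto\phi(a(x))\,\phi(a(x)^{-1}x)$ is a Borel lift of $f$.

(3)$\Rightarrow$(4) Let $\phi$ be a Borel lift. Then $\widehat{\Gamma}(f)=\{(g,h):\phi(g)^{-1}h\in M\}$ is a Borel subgroup. Computing in the group $H/M$, we find that
\[
(g,h)^{-1}(g',h')\in\widehat{\Gamma}(f)\iff h\phi(g)^{-1}M=h'\phi(g')^{-1}M.
\]
So the coset relation of $\widehat{\Gamma}(f)$ is Borel reducible to $E_M^H$, and Corollary~\ref{cor:objects} applies.

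(4)$\Rightarrow$(1) Polish subgroups are Borel.
\end{proof}

\subsection{Groups with an analytic cover}

The lifted graph of the identity of $G/N$ is $E_N^G$. The lifted graph of a composite is the relational composite of the lifted graphs. Both are analytic for objects and morphisms of $\mathbf{AC}$, so $\mathbf{AC}$ is a category.

\begin{proof}[Proof of Theorem~\ref{thm:completion}]
By Corollary~\ref{cor:objects}, the objects $G/N$ of $\mathbf{AC}$ such that $E_1$ is not Borel reducible to $E_N^G$ are exactly the groups with a Polish cover. By Proposition~\ref{prop:morphisms}, the morphisms of $\mathbf{AC}$ between them are exactly the homomorphisms with a Borel lift. So the full subcategory in question is $\mathbf{PC}$, which is equivalent to $\Ex(\mathbf{P})$ by \cite[Theorem~4.9]{Lexact}.

Finally, let $f:G/N\to H/M$ be an injective morphism of $\mathbf{AC}$, with $M$ Polish. By Proposition~\ref{prop:morphisms}, $f$ has a Borel lift, and this lift reduces $E_N^G$ to $E_M^H$. By Corollary~\ref{cor:objects}, $N$ is Polish.
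\end{proof}

\end{document}
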